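\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Cn}{\mathbb C^n}
\newcommand{\En}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\Rem}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Sharp complex Hessian Sobolev inequality]{Sharp Sobolev inequality for the complex $k$-Hessian operator and the critical complex Hessian equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Sobolev inequality for the complex $k$-Hessian energy in $\Cn$, $2\le k\le n-1$, at the critical exponent $n(k+1)/(n-k)$, and we determine its best constant and all extremal functions. The endpoint volume--capacity inequality follows. We also classify the classical solutions of the critical complex $k$-Hessian equation that have finite mass and vanish at infinity. The proofs rest on a Serrin--Zou type identity, which shows that the energy of the $k$-subharmonic envelope is nonincreasing along a fast diffusion flow.
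\end{abstract}
\keywords{Complex Hessian operator, sharp Sobolev inequality, classification of solutions, Serrin--Zou type identity, fast diffusion}
\subjclass[2020]{32W20, 35A23, 35B08, 35B33, 35J60}
\maketitle
\tableofcontents

\section{Introduction}
Sharp Sobolev inequalities and the classification of their critical points are basic tools for elliptic problems with critical growth. Dou, Han, Yuan and Zhou \cite{DHYZ} recently found all extremal functions of the Onofri trace inequality by an integral identity, with no use of reflections or rearrangements. In this paper we carry their method to the complex $k$-Hessian operator, for which neither of these classical tools is available. We begin with the background.

\subsection{Sobolev inequality and critical equations}
The best constant in the Sobolev inequality on $\mathbb R^N$ is due to Aubin \cite{Au} and Talenti \cite{Ta}. Caffarelli, Gidas and Spruck \cite{CGS} classified the positive solutions of its Euler--Lagrange equation by moving planes. For the real $k$-Hessian operator, Tso \cite{Tso} identified the critical exponent. Wang \cite{W} proved the corresponding sharp inequality, using moving planes to reduce it to radial functions.

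A second approach goes back to Obata \cite{O} and was developed for quasi-linear equations by Serrin and Zou \cite{SZ}. One looks for a vector field whose divergence is a nonnegative expression that vanishes only on the expected solutions. Ciraolo, Figalli and Roncoroni \cite{CFR} treated critical anisotropic $p$-Laplace equations in this way, and Chang, Gursky and Yang \cite{CGY} treated the conformal $\sigma_2$-equation. In \cite{DHYZ}, such an identity is integrated against cut-off functions, with the help of asymptotic estimates and a Pohozaev identity. The result is an overdetermined system for an auxiliary function, which can be solved explicitly. See also \cite{DGHP}.

\subsection{Complex Hessian Sobolev inequality and our motivations}
Let $\sigma_j$ be the $j$-th elementary symmetric function and let
\[
\Gamma_k=\{\lambda\in\mathbb R^n:\sigma_1(\lambda)>0,\dots,\sigma_k(\lambda)>0\}.
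\]
We write $\sigma_j[u]$ for $\sigma_j$ of the eigenvalues of the complex Hessian $(u_{i\bar j})$. A subharmonic function is \emph{$k$-subharmonic} if the complex Hessians of its mollifications have eigenvalues in $\overline{\Gamma_k}$. A locally bounded $k$-subharmonic function has a Hessian measure
\[
H_k(u)=c_{n,k}(dd^cu)^k\wedge(dd^c|z|^2)^{n-k},
\]
see \cite{Bl,DK,Lu}. We choose $c_{n,k}$ so that $H_k(u)=\sigma_k[u]\,\mathrm dV$ for $u\in C^{1,1}_{\rm loc}$, where $\mathrm dV$ is Lebesgue measure. For $k<n$, scaling suggests the inequality
\begin{equation}\label{question}
S\,\|u\|_{L^{k^*}(\Omega)}^{k+1}\le\int_\Omega(-u)H_k(u),\qquad k^*:=\frac{n(k+1)}{n-k},
\end{equation}
for $k$-subharmonic $u$ vanishing on $\partial\Omega$. For $k=1$ this is the classical Sobolev inequality in $\mathbb R^{2n}$.

C.~Li \cite{CLi} used a Pohozaev identity to locate the critical exponent for complex Hessian equations. Dinew and Ko{\l}odziej \cite{DK} proved the volume--capacity estimate $|K|\le C\operatorname{cap}_k(K,\Omega)^{r}$ for $r<n/(n-k)$. {\AA}hag and Czy\.z \cite{AC} obtained \eqref{question} on bounded domains with $k^*$ replaced by any smaller exponent; see also Wang and Zhou \cite{WZ}. These results stop short of the endpoint.

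The arguments of the real case do not transfer. A reflection in a real hyperplane does not preserve $\sigma_k[u]$ when $k\ge2$, and Schwarz symmetrization need not preserve even subharmonicity \cite{BB14}. For $k=n$, the place of \eqref{question} is taken by the Moser--Trudinger inequality of Berman and Berndtsson \cite{BB22}. Their symmetry conjecture for the associated equation was settled very recently by Chen and Ma \cite{CM} in the smooth class, and by Deng, Wang and Zhou \cite{DWZ}.

This leaves the following question for $2\le k\le n-1$: \textbf{does \eqref{question} hold, and what are its best constant and extremal functions?} We know of no earlier proof of \eqref{question} in this range with any positive constant. We answer the whole question.

\subsection{Our main results}
From now on $2\le k\le n-1$. For a domain $\Omega\subseteq\Cn$, define
\[
\K(\Omega):=\{u\le0\ \text{$k$-subharmonic in }\Omega:\ \{u<-\eps\}\Subset\Omega\text{ for all }\eps>0\},
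\]
and write $\K=\K(\Cn)$. The energy of a bounded $u\in\K(\Omega)$ is $\En(u):=\int_\Omega(-u)H_k(u)$. In general we put $\En(u):=\lim_{j\to\infty}\En(\max\{u,-j\})$, which is a nondecreasing limit by Lemma \ref{energy}. Set
\[
S_{n,k}:=\binom nk\Big(\frac{(n-k)\pi}{k}\Big)^k\Big(\frac{\Gamma(n/k)}{\Gamma(n+n/k)}\Big)^{k/n}.
\]

\begin{theorem}\label{main}
For every domain $\Omega\subseteq\Cn$ and every $u\in\K(\Omega)$,
\begin{equation}\label{sob}
S_{n,k}\,\|u\|_{L^{k^*}(\Omega)}^{k+1}\le\En(u).
\end{equation}
The constant is optimal on $\Cn$ and on every ball. If $0<\En(u)<\infty$, then equality holds if and only if $\Omega=\Cn$ and
\begin{equation}\label{bubble}
u(z)=-\big(a+b|z-z_0|^2\big)^{-\frac{n-k}{k}}
\end{equation}
for some $a,b>0$ and $z_0\in\Cn$.
\end{theorem}

Recall that $\operatorname{cap}_k(K,\Omega)$ is the supremum of $\int_KH_k(w)$ over all $k$-subharmonic $w$ in $\Omega$ with $-1\le w\le0$. We obtain the endpoint case of the estimate in \cite{DK}.

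\begin{corollary}\label{cap}
If $K$ is a compact subset of a bounded domain $\Omega$, then
\[
S_{n,k}|K|^{\frac{n-k}{n}}\le\operatorname{cap}_k(K,\Omega).
\]
\end{corollary}

After normalization, the Euler--Lagrange equation of \eqref{sob} on $\Cn$ is
\begin{equation}\label{eq}
\sigma_k[u]=(-u)^{p},\quad u<0\quad\text{in }\Cn,\qquad p:=k^*-1=\frac{k(n+1)}{n-k}.
\end{equation}
We consider solutions that satisfy
\begin{equation}\label{mass}
\int_{\Cn}(-u)^{k^*}\mathrm dV<\infty,\qquad\lim_{|z|\to\infty}u(z)=0.
\end{equation}

\begin{theorem}\label{class}
Let $u\in C^2(\Cn)$ be a $k$-subharmonic solution of \eqref{eq} satisfying \eqref{mass}. Then $u$ has the form \eqref{bubble}, with $\binom nk\big(\frac{n-k}{k}\big)^kab^k=1$.
\end{theorem}

\begin{remark}
(i) Theorem \ref{main} assumes no regularity of an extremal function. Theorem \ref{class} assumes no rate of decay and no bound on derivatives.

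(ii) By monotone convergence, \eqref{sob} extends to the Cegrell class of finite energy \cite{Lu}. It also yields a sharp Sobolev inequality for the linearized operator, Proposition \ref{linsob}.

(iii) We do not claim that the constant in Corollary \ref{cap} is optimal.
\end{remark}

The scheme of the classification comes from \cite{DHYZ}: a Serrin--Zou type identity, a cut-off argument justified by estimates at infinity, and an auxiliary function whose Hessian turns out to be scalar. The identity needed here is Proposition \ref{identity}. It holds for all smooth negative $k$-subharmonic functions, not only for solutions, and we use this freedom to prove the inequality itself. The identity gives a sign to the derivative of $\En$ along a fast diffusion flow that preserves the $L^{k^*}$ norm. The use of such flows for sharp inequalities follows \cite{CCL,DEL}. We cannot assume that the flow preserves $k$-subharmonicity, so we evaluate the energy on the $k$-subharmonic envelope, a device borrowed from Berman and Boucksom \cite{BBo}.

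Section \ref{S2} contains the identity. Section \ref{S3} proves \eqref{sob}, its optimality and Corollary \ref{cap}. Section \ref{S4} gives the integral estimate at infinity for solutions of \eqref{eq}. In Section \ref{S5} we classify the solutions and the extremal functions. The properties of the energy that we use are proved in Appendix \ref{SA}.

Throughout the paper, $\|\cdot\|$ is the $L^{k^*}$ norm, unmarked integrals are over $\Cn$, and
\[
\beta:=\frac{k}{n-k},\qquad\kappa:=1+\beta=\frac n{n-k},\qquad u_*:=-(1+|z|^2)^{-1/\beta}.
\]
Thus $k^*=(k+1)\kappa$ and $p=k\kappa+\beta=(n+1)\beta$. We write $\Delta=\sum_i\partial_i\partial_{\bar i}$, which is one quarter of the real Laplacian, and $\dv(f\partial g)=\re\sum_i\partial_{\bar i}(fg_i)$. The symbols $\nabla$ and $D^2$ denote real derivatives. Functions of the form \eqref{bubble} are called \emph{bubbles}.

\section{A Serrin--Zou type identity}\label{S2}
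For a $k$-subharmonic function $u$, put $F^{i\bar j}=\partial\sigma_k/\partial u_{i\bar j}$ and
\[
L\phi=F^{i\bar j}\phi_{i\bar j},\qquad F(\phi,\psi)=\re F^{i\bar j}\phi_i\psi_{\bar j},
\]
with summation over repeated indices. We write $F[u]$ to show the dependence on $u$. The following facts are standard \cite{Ga,Bl}. Deleting one entry of a vector in $\Gamma_k$ gives a vector in $\Gamma_{k-1}$. The matrix $F$ is divergence free and nonnegative, and it is positive where $\sigma_k[u]>0$. Moreover $Lu=k\sigma_k[u]$, and for smooth $k$-subharmonic $u,w$,
\begin{equation}\label{garding}
F[u+w]\ge F[u],\qquad Lw\ge k\,\sigma_k[u]^{1-\frac1k}\sigma_k[w]^{\frac1k}.
\end{equation}

For a negative function $u$ we set
\[
U=-u,\qquad q=\sum_i|u_i|^2,\qquad v=U^{-\beta},\qquad\Phi=U^{-2-\beta}q=\frac{\sum_i|v_i|^2}{\beta^2v}.
\]
Then
\begin{equation}\label{vder}
v_{i\bar j}=\beta U^{-\kappa}\Big(u_{i\bar j}+\kappa\frac{u_iu_{\bar j}}U\Big),\qquad
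v_{ij}=\beta U^{-\kappa}E_{ij},\quad E_{ij}:=u_{ij}+\kappa\frac{u_iu_j}U.
\end{equation}
We also define
\begin{equation}\label{Vdef}
\V[u]:=U^{-\beta}\Big(\Delta u-k\kappa\frac qU\Big)=U\Big(\frac{\Delta v}{\beta}-k^*\Phi\Big).
\end{equation}

Suppose that $v=a+b|z-z_0|^2>0$ on an open set, with $a\in\mathbb R$ and $b>0$. The eigenvalues of $(u_{i\bar j})$ are then $\beta^{-1}bv^{-n/k}(1,\dots,1,1-\frac nk\vartheta)$, where $\vartheta=1-a/v$. Since $\sigma_j(1,\dots,1,1-\frac nk\vartheta)=\binom nj(1-\frac jk\vartheta)$, the function $u$ is $k$-subharmonic when $a\ge0$, and in all cases
\begin{equation}\label{bubbleeq}
\sigma_k[u]=\binom nk\beta^{-k}ab^k\,U^{p}.
\end{equation}

\subsection{An algebraic inequality}
\begin{lemma}\label{alg}
Let $\lambda\in\overline{\Gamma_k}$, $\tau\in\mathbb R$ and $F_j=\partial\sigma_k/\partial\lambda_j$. For each $i$,
\[
N_i(\lambda,\tau):=\sum_jF_j\lambda_j^2-\frac kn\sigma_1\sigma_k+2\tau(\kappa F_i\lambda_i-\beta\sigma_k)+\kappa\tau^2F_i\ge0.
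\]
If $\sigma_k>0$ and $N_i=0$, then $\lambda_j=\lambda_i+\kappa\tau>0$ for all $j\ne i$.
\end{lemma}
\begin{proof}
By continuity we may assume $\lambda\in\Gamma_k$, and we take $i=1$. Put $s_j=\sigma_j(\lambda_2,\dots,\lambda_n)$ and $\ell=\beta s_k/s_{k-1}$. We have
\[
F_1=s_{k-1}>0,\qquad\sigma_j=s_j+\lambda_1s_{j-1},\qquad\sum_jF_j\lambda_j^2=\sigma_1\sigma_k-(k+1)\sigma_{k+1}.
\]
Hence
\[
\kappa N_1=\sigma_1\sigma_k-\kappa(k+1)\sigma_{k+1}+2\kappa\tau s_{k-1}(\lambda_1-\ell)+\kappa^2\tau^2s_{k-1}.
\]
We claim that
\begin{equation}\label{squares}
\begin{split}
\kappa N_1={}&s_{k-1}(\lambda_1+\kappa\tau-\ell)^2+\sigma_k\big(s_1-(n-1)\ell\big)\\
&+\kappa\Big(\beta(n-k-1)\frac{s_k^2}{s_{k-1}}-(k+1)s_{k+1}\Big).
\end{split}
\end{equation}
The terms containing $\tau$ agree in the two expressions, as do $\lambda_1^2s_{k-1}$, $s_1\sigma_k$ and the term in $s_{k+1}$. The coefficients of $\lambda_1s_k$ agree because $1-\kappa(k+1)=-(n+1)\beta$. The total coefficient of $s_k^2/s_{k-1}$ in \eqref{squares} is $\beta[\beta-(n-1)+\kappa(n-k-1)]=0$. This proves the claim.

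The last bracket in \eqref{squares} is nonnegative by Newton's inequality in $n-1$ variables. It vanishes when $k=n-1$. Next let $\bar s_j=s_j/\binom{n-1}{j}$. Since $\bar s_1,\dots,\bar s_{k-1}>0$, Newton's inequalities give
\[
\bar s_1\ge\frac{\bar s_2}{\bar s_1}\ge\dots\ge\frac{\bar s_k}{\bar s_{k-1}}=\ell.
\]
So all three terms in \eqref{squares} are nonnegative. If $N_1=0$, then $\bar s_1=\ell$, and hence $\bar s_1^2=\bar s_2$. This gives $\lambda_2=\dots=\lambda_n=\ell>0$, and the first term gives $\lambda_1+\kappa\tau=\ell$.
\end{proof}

\subsection{A differential identity}
Define $\Rem=F^{i\bar j}E_{il}\overline{E_{jl}}+\mathcal N$, where
\[
\mathcal N=F^{i\bar j}u_{i\bar l}u_{l\bar j}-\frac kn\sigma_1\sigma_k+\frac2U\big(\kappa F^{i\bar j}u_{i\bar l}u_lu_{\bar j}-\beta q\sigma_k\big)+\frac{\kappa q}{U^2}F(u,u).
\]
Let $\mathcal L\phi=\re\partial_{\bar j}(U^2F^{i\bar j}\phi_i)=U^2L\phi-2UF(u,\phi)$. This operator is formally self-adjoint.

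\begin{proposition}\label{identity}
Let $u<0$ be smooth and $k$-subharmonic in $\Cn$. Then $\Rem\ge0$ and
\begin{equation}\label{SZ}
\mathcal L\Phi-2\dv(U^{-\beta}\sigma_k\partial u)=U^{-\beta}\Rem-\Big(2-\frac kn\Big)\sigma_k\V[u].
\end{equation}
If $\Rem\equiv0$ and $\sigma_k[u]\not\equiv0$, then $u$ is a bubble.
\end{proposition}
\begin{proof}
\textbf{Step 1. The identity.} From $U^2\Phi_i=U^{-\beta}q_i+(\kappa+1)U^{-\kappa}qu_i$ we get
\[
U^\beta\mathcal L\Phi=Lq+\frac{2\kappa}UF(q,u)+\kappa(\kappa+1)\frac q{U^2}F(u,u)+k(\kappa+1)\frac qU\sigma_k.
\]
We have $q_i=u_{il}u_{\bar l}+u_{i\bar l}u_l$ and
\[
Lq=F^{i\bar j}u_{il}u_{\bar j\bar l}+F^{i\bar j}u_{i\bar l}u_{l\bar j}+2\re(u_l\partial_{\bar l}\sigma_k).
\]
Completing the square in $u_{il}$ gives
\[
U^\beta\mathcal L\Phi=\Rem+\frac kn\sigma_1\sigma_k+\big(2\beta+k(\kappa+1)\big)\frac qU\sigma_k+2\re(u_l\partial_{\bar l}\sigma_k).
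\]
On the other hand,
\[
U^\beta\dv(U^{-\beta}\sigma_k\partial u)=\sigma_1\sigma_k+\beta\frac qU\sigma_k+\re(u_l\partial_{\bar l}\sigma_k).
\]
Since $\kappa+1=(2-\frac kn)\kappa$, these two formulas give \eqref{SZ}.

\textbf{Step 2. The sign.} At a given point, diagonalize $(u_{i\bar j})$ by a unitary change of coordinates, and let $\lambda$ be its vector of eigenvalues. Choose $\theta_i\ge0$ with $\sum_i\theta_i=1$ and $|u_i|^2=\theta_iq$. Then
\[
\mathcal N=\sum_i\theta_iN_i(\lambda,q/U)\ge0
\]
by Lemma \ref{alg}. Hence $\Rem\ge0$.

\textbf{Step 3. Rigidity.} Suppose that $\Rem\equiv0$, and let $G$ be a component of $\{\sigma_k[u]>0\}$. In $G$ we have $F>0$, so $E_{ij}=0$ and $\mathcal N=0$. At a point where $q=0$, Lemma \ref{alg} shows that all $\lambda_i$ are equal. At a point where $q>0$, it shows that $\lambda_i$ is strictly smaller than every other eigenvalue whenever $\theta_i>0$. Only one $\theta_i$ can therefore be nonzero.

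In both cases \eqref{vder} gives $v_{ij}=0$ and $v_{i\bar j}=b\delta_{ij}$ for a positive function $b$. For each $l$ we have $\partial_lb=\partial_{\bar l}v_{ll}=0$, so $b$ is constant and $v=a+b|z-z_0|^2$ in $G$. By \eqref{bubbleeq}, $a>0$ and $\sigma_k[u]>0$ on $\overline G$. Thus $G=\Cn$.
\end{proof}

\subsection{The integral identity}
Put $e=F(u,u)+U\sigma_k[u]$. Fix a smooth nondecreasing function $\eta$ with $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$, and let $\eta_\eps=\eta(U/\eps)$.

\begin{proposition}\label{integral}
Let $u\in\K\cap C^{1,1}_{\rm loc}$ be negative. Then $\int e=(k+1)\En(u)$. If $\int\Phi e<\infty$, then
\begin{equation}\label{intid}
\lim_{\eps\to0}\int\eta_\eps\sigma_k\V[u]=\int\sigma_k\V[u]=\frac n{2n-k}\int U^{-\beta}\Rem\ \in[0,\infty].
\end{equation}
\end{proposition}
\begin{proof}
Testing $Lu=k\sigma_k$ with the compactly supported function $(U-\eps)_+$ gives $\int_{\{U>\eps\}}F(u,u)=k\int(U-\eps)_+\sigma_k$. The first assertion follows as $\eps\to0$.

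Suppose that $u$ is smooth. Multiply \eqref{SZ} by $\eta_\eps$, which has compact support, and integrate by parts. Both $\mathcal L\eta_\eps$ and $\nabla\eta_\eps$ vanish outside $\{\eps\le U\le2\eps\}$. On this set,
\[
|\mathcal L\eta_\eps|\le Ce,\qquad U^{-\beta}\sigma_k|\nabla u||\nabla\eta_\eps|\le C\Phi U\sigma_k,
\]
where $C$ depends only on $n,k,\eta$. Therefore
\begin{equation}\label{cutoff}
\Big|\Big(2-\frac kn\Big)\int\eta_\eps\sigma_k\V[u]-\int\eta_\eps U^{-\beta}\Rem\Big|\le C\int_{\{\eps\le U\le2\eps\}}\Phi e.
\end{equation}
No derivative of order higher than two appears here. If $u$ is only $C^{1,1}_{\rm loc}$, its mollifications lie in $\K$ and converge to $u$ uniformly. Their first and second derivatives converge almost everywhere and are locally uniformly bounded. Hence \eqref{cutoff} still holds, and $\Rem\ge0$ almost everywhere.

The negative part of $\sigma_k\V[u]$ is at most $k\kappa\Phi e$, which is integrable. Since $\eta_\eps\uparrow1$, monotone convergence in \eqref{cutoff} gives \eqref{intid}.
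\end{proof}

\section{Sharp complex Hessian Sobolev inequality}\label{S3}
In this section we deform a negative function by the equation
\begin{equation}\label{flow}
\partial_t\psi=\V[\psi].
\end{equation}
We write $\psi_t=\psi(\cdot,t)$. In terms of $\varrho=(-\psi)^{k^*}$ and $v=(-\psi)^{-\beta}=\varrho^{m-1}$, equation \eqref{flow} reads
\begin{equation}\label{fde}
\partial_t\varrho=\frac1m\Delta\varrho^m,\qquad\partial_tv=v\Delta v-\Big(n+\frac nk\Big)\sum_i|v_i|^2,
\end{equation}
where $m=1-\frac k{n(k+1)}$. With $N=2n$, we have $1-\frac2N<m<1$. We recall the classical theory of the fast diffusion equation in this range.

\begin{theoremA}[\cite{AB,FK,HP,Va}]
For each nonzero $0\le\varrho_0\in L^1(\Cn)$, the first equation in \eqref{fde} has a unique solution $\varrho\in C([0,\infty);L^1)$ with initial value $\varrho_0$ that is smooth and positive for $t>0$. Moreover:
\begin{enumerate}
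\item[(a)] The flow preserves the integral and the pointwise order, and it is a contraction in $L^1$.
\item[(b)] $\Delta\varrho^{m-1}\le C(n,k)/t$.
\item[(c)] If two solutions have the same integral, their $L^1$ distance tends to $0$ as $t\to\infty$.
\end{enumerate}
\end{theoremA}

Convergence of $\varrho$ in $L^1$ is equivalent to convergence of $\psi$ in $L^{k^*}$. For $b,D>0$, direct substitution gives the Barenblatt solutions
\begin{equation}\label{baren}
v_D(z,t)=b\Big(DT^k+\frac{|z|^2}T\Big),\qquad T=1+\frac nkbt.
\end{equation}

\subsection{Regularity of the envelope}
Let $P\psi$ be the supremum of all $k$-subharmonic functions on $\Cn$ that lie below $\psi$.

\begin{lemma}\label{env}
Let $\psi\in C^2(\Cn)$ be negative. Suppose that, for some $a_1,a_2,b>0$,
\begin{equation}\label{trap}
a_1+b|z|^2\le(-\psi)^{-\beta}\le a_2+b|z|^2,\qquad|D^2\psi|\le C|\psi|.
\end{equation}
Then $w=P\psi$ belongs to $\K\cap C^{1,1}_{\rm loc}$ and lies above a bubble. Moreover, $\sigma_k[w]=0$ almost everywhere on $\{w<\psi\}$, and
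\begin{equation}\label{sign}
\int\V[\psi]\,\sigma_k[w]\ge0.
\end{equation}
\end{lemma}
\begin{proof}
Put $\phi_j=-(a_j+b|z|^2)^{-1/\beta}$. Then $\phi_1\le w\le\psi\le\phi_2$. The upper semicontinuous regularization of $w$ is $k$-subharmonic and lies below $\psi$, so it equals $w$. Hence $w\in\K$ and $\En(w)\le\En(\phi_1)<\infty$.

By \eqref{trap}, for small $h\in\Cn$ and all $z$,
\[
\tfrac12\big(w(z+h)+w(z-h)\big)\le\tfrac12\big(\psi(z+h)+\psi(z-h)\big)\le(1-C|h|^2)\psi(z).
\]
The left side divided by $1-C|h|^2$ is thus a competitor for $P\psi$. It follows that
\[
w(z+h)+w(z-h)-2w(z)\le2C|h|^2|w(z)|.
\]
Together with $\Delta w\ge0$, this gives $w\in C^{1,1}_{\rm loc}$ and $|D^2w|\le C|w|$.

Each point of $\{w<\psi\}$ lies in a ball $B$ with $\sup_Bw<\inf_B\psi$. In $B$, replace $w$ by the continuous $k$-subharmonic solution of $H_k=0$ with the same boundary values \cite{Bl}. The result is a competitor lying above $w$, so it equals $w$. Thus $H_k(w)=0$ on $\{w<\psi\}$.

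Let $r=1+|z|$ and $f=w-\phi_2$. Then $|f|\le Cr^{-2/\beta-2}$ and $|D^2f|\le Cr^{-2/\beta}$. Taylor's formula with step $1/r$ gives $|\nabla f|\le Cr^{-2/\beta-1}$. The same bound follows for $\nabla w$. Since $|w|\ge cr^{-2/\beta}$, the function $\Phi$ associated with $w$ is bounded. Proposition \ref{integral} now yields $\int\V[w]\sigma_k[w]\ge0$.

Finally, $\psi-w$ attains its minimum on $\{w=\psi\}$. Almost everywhere on this set we have $\nabla\psi=\nabla w$ and $\Delta\psi\ge\Delta w$, so $\V[\psi]\ge\V[w]$. This proves \eqref{sign}.
\end{proof}

\subsection{Monotonicity of the energy}
Call a smooth negative function $\psi_0$ on $\Cn$ \emph{admissible} if, for some $M>0$, we have $\psi_0\ge Mu_*$ everywhere and $\psi_0=Mu_*$ outside a compact set. It need not be $k$-subharmonic.

\begin{proposition}\label{mono}
Let $\psi_t$ solve \eqref{flow} with admissible initial value $\psi_0$. Then $\psi_t$ satisfies the hypotheses of Lemma \ref{env} for each $t\ge0$, and
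\[
\En(P\psi_0)\ge\En(P\psi_t)\ge S_{n,k}\|\psi_0\|^{k+1}.
\]
\end{proposition}
\begin{proof}
\textbf{Step 1. Estimates on a bounded time interval.} Take $b=M^{-\beta}$ in \eqref{baren}. At $t=0$ we have $v_{D_1}\le v\le v_{D_2}$ with $D_1=1$ and $D_2$ large. By Theorem A(a), these inequalities persist.

Fix $t_0>0$. For $R\ge1$, the functions $R^{-2}v(Rz,t)$ solve the second equation in \eqref{fde}. On $\{\frac12<|z|<4\}\times[0,t_0]$ they lie between two positive constants independent of $R$. Their initial values are uniformly bounded there in every $C^j$ norm. The corresponding equation for $\varrho$ is uniformly parabolic, so the local H\"older and Schauder estimates \cite{LSU} apply, up to $t=0$. They also apply on a fixed ball. We obtain
\[
|\nabla v|\le C(1+|z|),\qquad|D^2v|\le C\qquad\text{on }\Cn\times[0,t_0].
\]
Hence $|D^2\psi|+|\partial_t\psi|\le C|\psi|$, and Lemma \ref{env} applies to $\psi_t$.

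\textbf{Step 2. Monotonicity.} Let $w_t=P\psi_t$. We have $w_s\le\psi_s$ everywhere, while $w_t=\psi_t$ on the support of $H_k(w_t)$. By Lemma \ref{energy}(ii),
\begin{equation}\label{diff}
\En(w_s)-\En(w_t)\ge(k+1)\int(\psi_t-\psi_s)\,\sigma_k[w_t]
\end{equation}
for all $s,t\in[0,t_0]$. Here $|\psi_t-\psi_s|\le C|t-s||\psi_t|$, and $\int|\psi_t|\sigma_k[w_t]=\En(w_t)\le C$. Exchanging $s$ and $t$ shows that $\En(w_t)$ is Lipschitz on $[0,t_0]$. At a point of differentiability, divide \eqref{diff} by $t-s$ and let $s\uparrow t$. Dominated convergence and \eqref{sign} give
\[
-\frac{\mathrm d}{\mathrm dt}\En(w_t)\ge(k+1)\int\V[\psi_t]\,\sigma_k[w_t]\ge0.
\]

\textbf{Step 3. The limit $t\to\infty$.} We have
\[
\int|u_*|^{k^*}=\frac{\pi^n\Gamma(n/k)}{\Gamma(n+n/k)}.
\]
The quotient $\En(u)/\|u\|^{k+1}$ is invariant under translations, dilations and multiplication by positive constants. So \eqref{bubbleeq} gives
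\begin{equation}\label{attained}
\En(\phi)=S_{n,k}\|\phi\|^{k+1}\quad\text{for every bubble }\phi.
\end{equation}
Choose $D$ so that the bubbles $\phi_t=-v_D(\cdot,t)^{-1/\beta}$ satisfy $\|\phi_t\|=\|\psi_0\|$. By \eqref{bubbleeq}, $\sigma_k[\phi_t]=c|\phi_t|^p$ with $c$ independent of $t$. Lemma \ref{energy}(ii), the inequality $w_t\le\psi_t$ and H\"older's inequality yield
\begin{align*}
\En(w_t)&\ge\En(\phi_t)+(k+1)\int(\phi_t-\psi_t)\,\sigma_k[\phi_t]\\
&\ge S_{n,k}\|\psi_0\|^{k+1}-(k+1)c\,\|\psi_0\|^p\|\phi_t-\psi_t\|.
\end{align*}
The last norm tends to zero by Theorem A(c). Since $\En(w_t)$ is nonincreasing, the proposition follows.
\end{proof}

\subsection{The inequality and its optimality}
We extend functions in $\K(\Omega)$ by zero outside $\Omega$.

\begin{proposition}\label{ineq}
Let $u\in\K(\Omega)$, $u\not\equiv0$ and $\En(u)<\infty$. Then \eqref{sob} holds, and there are admissible functions $\psi^j$ such that
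\begin{equation}\label{approx}
\|\psi^j-u\|\to0,\qquad\limsup_{j\to\infty}\En(P\psi^j)\le\En(u).
\end{equation}
\end{proposition}
\begin{proof}
By the maximum principle, $u<0$ in $\Omega$. Since $u$ is upper semicontinuous, there are nonzero $\varphi_j\in C_c^\infty(\Omega)$ with $u\le\varphi_j\le0$ and $\varphi_j\to u$ pointwise.

Fix $\varphi=\varphi_j$ and let $K$ be its support. Choose $c,M>0$ so that $u\le-c$ and $Mu_*\le\varphi-2$ on $K$. Let $\chi$ be smooth on $(0,\infty)$, with $0<\chi(s)\le\min\{s,1\}$, $\chi(s)=s$ for $s\le\frac12$, and $\chi(s)=1$ for $s\ge2$. For $0<\eps<1$, set
\[
\psi=\varphi-\eps\chi(M|u_*|/\eps),\qquad w=P\psi.
\]
Then $\psi$ is admissible, $\psi=\varphi-\eps$ on $K$, and $\|\psi-\varphi\|\to0$ as $\eps\to0$. The measure $H_k(w)$ is carried by $Z=\{w=\psi\}$.

Let $u'=(1+2\eps/c)u$ and $\tilde w=\max\{w,u'\}$ in $\Omega$. Then $\tilde w$ is a bounded element of $\K(\Omega)$. The set $Z\cap K$ is contained in the open set $\{w>u'\}$, where $\tilde w=w$. Lemma \ref{energy}(i) gives
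\[
\int_K(-w)H_k(w)\le\En(\tilde w)\le(1+2\eps/c)^{k+1}\En(u).
\]
On $Z\setminus K$ we have $w\ge\max\{Mu_*,-\eps\}$, and this maximum belongs to $\K$. Since $w\ge Mu_*$ everywhere, the same lemma gives
\[
\int_{\Cn\setminus K}(-w)H_k(w)\le\int\min\{M|u_*|,\eps\}\,H_k(Mu_*)\longrightarrow0\quad\text{as }\eps\to0.
\]

For small $\eps$ we thus obtain an admissible $\psi^j$ with $\|\psi^j-\varphi_j\|\le1/j$ and $\En(P\psi^j)\le\En(u)+1/j$. Proposition \ref{mono} and Fatou's lemma give \eqref{sob}. In particular $u\in L^{k^*}$, so $\|\varphi_j-u\|\to0$ by dominated convergence.
\end{proof}

The remaining cases of \eqref{sob} are trivial. By \eqref{attained}, the constant is optimal on $\Cn$. The functions $u_*+(1+R^2)^{-1/\beta}$ belong to $\K(B_R)$, and their quotients tend to $S_{n,k}$ as $R\to\infty$. By dilation and translation, the constant is optimal on every ball.

\begin{proof}[Proof of Corollary \ref{cap}]
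The capacity does not increase when $\Omega$ is enlarged, so we may assume that $\Omega$ is a ball. Let $h$ be the regularized relative $k$-extremal function of $K$ \cite{DK,Lu}. Then $h\in\K(\Omega)$, $-1\le h\le0$, $h=-1$ almost everywhere on $K$, and $H_k(h)$ is supported in $K$. Hence
\[
S_{n,k}|K|^{\frac{n-k}n}\le S_{n,k}\|h\|^{k+1}\le\En(h)\le\operatorname{cap}_k(K,\Omega).\qedhere
\]
\end{proof}

\section{Asymptotic estimates}\label{S4}
To apply Proposition \ref{integral} to a solution of \eqref{eq}, we must show that $\int\Phi e<\infty$. We do this by comparing the solution with its rotations and dilations.

\subsection{Sobolev inequality for the linearized operator}
Let $u$ be smooth and $k$-subharmonic in $\Cn$, and let $\phi$ be Lipschitz with compact support. If $h$ is smooth and positive near the support of $\phi$, then
\begin{equation}\label{hardy}
\int\frac{-Lh}h\phi^2=\int\Big(2\frac\phi hF(h,\phi)-\frac{\phi^2}{h^2}F(h,h)\Big)\le\int F(\phi,\phi).
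\end{equation}
Sobolev inequalities for linearized real Monge--Amp\`ere operators were studied by Tian and Wang \cite{TW}. In our setting, \eqref{sob} gives the following.

\begin{proposition}\label{linsob}
For $u$ and $\phi$ as above,
\[
\int F(\phi,\phi)\ge kS_{n,k}^{1/k}\,\big\|\sigma_k[u]^{1-\frac1k}\phi^2\big\|_{L^{n/(n-1)}}.
\]
The constant is optimal.
\end{proposition}
\begin{proof}
Let $B$ be an open ball containing the support of $\phi$. Take $0<V\in C^\infty(\overline B)$ with $\vartheta:=S_{n,k}^{-1/k}\|V\|_{L^n(B)}<1$. Starting from $w_0=0$, solve
\[
\sigma_k[w_{j+1}]=V^k(1-w_j)^k\ \text{ in }B,\qquad w_{j+1}=0\ \text{ on }\partial B.
\]
Each right side is smooth and positive on $\overline B$, so there is a $k$-subharmonic solution in $C^\infty(\overline B)$ by \cite{SLi}. The comparison principle shows that $w_j$ decreases. Since $\frac kn+\frac{k+1}{k^*}=1$, inequality \eqref{sob} and H\"older's inequality give, with norms on $B$,
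\[
S_{n,k}\|w_{j+1}\|^{k+1}\le\|V\|_{L^n}^k\|1-w_j\|^k\|w_{j+1}\|.
\]
Thus $\|w_{j+1}\|\le\vartheta(|B|^{1/k^*}+\|w_j\|)$, and $\lim w_j$ is finite almost everywhere. Apply \eqref{hardy} with $h=1-w_{j+1}$ and use \eqref{garding}:
\[
\int F(\phi,\phi)\ge k\int_B\sigma_k[u]^{1-\frac1k}V\,\frac{1-w_j}{1-w_{j+1}}\,\phi^2.
\]
The quotient tends to $1$ almost everywhere. Fatou's lemma, followed by the supremum over $V$, proves the inequality. For $u=u_*$ and $\phi=(|u_*|-\eps)_+$, both sides tend to $k\En(u_*)$ as $\eps\to0$.
\end{proof}

\subsection{Integral estimate on the gradient at infinity}
A solution as in Theorem \ref{class} is smooth, because \eqref{eq} is locally uniformly elliptic at $u$.

\begin{proposition}\label{decay}
Under the assumptions of Theorem \ref{class}, $\int\Phi e<\infty$.
\end{proposition}
\begin{proof}
By \eqref{mass} and Proposition \ref{integral}, $u\in\K$ and $\int e<\infty$.

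\textbf{Step 1. Difference quotients.} For $|s|\le1$, let $u^s$ be one of the families
\[
u^s(z)=u(\exp(sA)z)\quad(A\text{ skew-Hermitian}),\qquad u^s(z)=\mathrm e^{2ns/k^*}u(\mathrm e^sz).
\]
Each $u^s$ satisfies \eqref{eq} and \eqref{mass}. Put $\phi=u^s-u$ and
\[
Y=\int\big(|u|^{p-1}+|u^s|^{p-1}\big)\phi^2.
\]
This integral is finite by \eqref{mass}. Subtracting the equations gives
\[
\tilde F^{i\bar j}\phi_{i\bar j}=|u^s|^p-|u|^p,\qquad\tilde F=\int_0^1F[(1-\theta)u+\theta u^s]\,\mathrm d\theta.
\]
The matrix $\tilde F$ is divergence free. By \eqref{garding} and homogeneity, $k\tilde F\ge F[f]$ for both $f=u$ and $f=u^s$. Testing with the compactly supported function $\phi_\eps=(|\phi|-\eps)_+\operatorname{sgn}\phi$, we find
\begin{equation}\label{cacc}
\int F[f](\phi_\eps,\phi_\eps)\le kpY,\qquad f\in\{u,u^s\}.
\end{equation}
Now $|f|^{p-1}=|f|^{k^*/n}\sigma_k[f]^{1-1/k}$. By H\"older's inequality, Proposition \ref{linsob} and \eqref{cacc},
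\[
\int_{\{|z|>R\}}|f|^{p-1}\phi_\eps^2\le pS_{n,k}^{-1/k}\Big(\int_{\{|z|>R\}}|f|^{k^*}\Big)^{1/n}Y.
\]
Fix $R$, independent of $s$, so that the right side is at most $Y/4$. Letting $\eps\to0$ and adding the two estimates, we obtain
\begin{equation}\label{Y}
Y\le2\int_{B_R}\big(|u|^{p-1}+|u^s|^{p-1}\big)\phi^2\le Cs^2.
\end{equation}

\textbf{Step 2. A weighted gradient estimate.} For $h=U^{1/2}$,
\[
\frac{-Lh}h=\frac{k\sigma_k}{2U}+\frac{F(u,u)}{4U^2}\ge\frac e{4U^2}.
\]
By \eqref{hardy}, \eqref{cacc} and \eqref{Y}, we have $\int U^{-2}\phi^2e\le Cs^2$. Divide by $s^2$ and apply Fatou's lemma. Since $\int e<\infty$, this gives
\[
\int U^{-2}(Az\cdot\nabla u)^2e<\infty
\]
for every skew-Hermitian $A$ and for $A=I$, where the dot is the real inner product. Let $A$ run through $I$ and a real basis of the skew-Hermitian matrices. For $z\ne0$ the vectors $Az$ span $\mathbb R^{2n}$. By compactness and homogeneity, $|z|^2q\le C\sum_A(Az\cdot\nabla u)^2$. Hence
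\begin{equation}\label{weighted}
\int|z|^2U^{-2}q\,e<\infty.
\end{equation}

\textbf{Step 3. A lower bound for $U$.} By \eqref{bubbleeq} with $a=0$, the function $G=-c|z|^{-2/\beta}$ is $k$-subharmonic and satisfies $\sigma_k[G]=0$ away from the origin. Choose $c>0$ so that $u\le G$ on $\partial B_1$. The comparison principle on large annuli gives $u\le G+\eps$ outside $B_1$ for every $\eps>0$. Thus $U^{-\beta}\le C|z|^2$ and $\Phi\le C|z|^2U^{-2}q$ for $|z|\ge1$. The proposition follows from \eqref{weighted}.
\end{proof}

\section{Classification}\label{S5}
Both classification results now reduce to showing that $\Rem\equiv0$.

\subsection{Proof of Theorem \ref{class}}
Since $p-\beta=k\kappa$, equation \eqref{eq} turns the last term of \eqref{SZ} into a divergence:
\[
\sigma_k\V[u]=U^{k\kappa}\Big(\Delta u-k\kappa\frac qU\Big)=\dv(U^{k\kappa}\partial u).
\]
Moreover $U^{k\kappa-1}q=\Phi U\sigma_k\le\Phi e$. By Proposition \ref{decay},
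\[
\Big|\int\eta_\eps\sigma_k\V[u]\Big|\le C\int_{\{\eps\le U\le2\eps\}}\Phi e\longrightarrow0\quad\text{as }\eps\to0.
\]
Proposition \ref{integral} gives $\Rem\equiv0$, so $u$ is a bubble by Proposition \ref{identity}. The relation between $a$ and $b$ follows from \eqref{bubbleeq}.\qed

\subsection{Completion of the proof of Theorem \ref{main}}
Bubbles give equality by \eqref{attained}. Conversely, let $u\in\K(\Omega)$ satisfy $0<\En(u)=S_{n,k}\|u\|^{k+1}<\infty$. Let $\psi^j$ be as in \eqref{approx}. Denote by $\psi_t^j$ and $\psi_t$ the solutions of \eqref{flow} with initial values $\psi^j$ and $u$. For $t>0$, the function $\psi_t$ is smooth and negative, and $\|\psi_t\|=\|u\|$.

\textbf{Step 1. $\psi_t\in\K$.} Fix $t>0$ and put $w^j=P\psi_t^j$. By Theorem A(a), $\|\psi^j_t-\psi_t\|\to0$. By \eqref{sob}, Proposition \ref{mono} and \eqref{approx},
\begin{equation}\label{chain}
S_{n,k}\|w^j\|^{k+1}\le\En(w^j)\le\En(u)+o(1)=S_{n,k}\|\psi_t\|^{k+1}+o(1).
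\end{equation}
Since $w^j\le\psi^j_t<0$, it follows that
\[
\|w^j-\psi^j_t\|^{k^*}\le\|w^j\|^{k^*}-\|\psi^j_t\|^{k^*}\longrightarrow0.
\]
Hence $w^j\to\psi_t$ in $L^{k^*}$, and $\psi_t$ is $k$-subharmonic.

Let $v$ and $\Phi$ be associated with $\psi_t$. By \eqref{vder}, \eqref{Vdef} and Theorem A(b),
\begin{equation}\label{ABest}
0\le\beta\kappa\Phi\le\Delta v\le\frac Ct,\qquad|\partial_t\psi|=|\V[\psi_t]|\le\frac Ct|\psi_t|.
\end{equation}
In particular $\sqrt v$ is globally Lipschitz. Since $v^{-k^*/\beta}$ is integrable, $v\to\infty$ at infinity. Thus $\psi_t$ is a bounded element of $\K$.

\textbf{Step 2. $\En(\psi_t)=\En(u)$.} Let $\phi=\max\{\psi_t,Mu_*\}$. The sub-mean value inequality gives $\limsup_jw^j\le\psi_t\le\phi$ at every point. By Lemma \ref{energy}(ii),
\[
\En(w^j)\ge(k+1)\int(-w^j)H_k(\phi)-k\En(\phi).
\]
Fatou's lemma and \eqref{chain} give $\En(u)\ge\En(\phi)$. On any given ball, $\phi=\psi_t$ when $M$ is large. Hence $\En(\psi_t)\le\En(u)$. The reverse inequality follows from \eqref{sob}.

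\textbf{Step 3. $\psi_t$ is a bubble.} For $s$ near $t$, \eqref{ABest} gives $|\psi_s-\psi_t|\le C|s-t||\psi_t|$. By Step 2 and Lemma \ref{energy}(ii),
\[
\int(\psi_t-\psi_s)\,\sigma_k[\psi_t]\le0.
\]
Divide by $t-s$ and let $s\uparrow t$. Dominated convergence gives $\int\V[\psi_t]\sigma_k[\psi_t]\le0$. Since $\Phi$ is bounded and $\En(\psi_t)<\infty$, Proposition \ref{integral} applies and yields $\Rem\equiv0$. Also $\sigma_k[\psi_t]\not\equiv0$, because $\En(\psi_t)>0$. By Proposition \ref{identity}, $\psi_t$ is a bubble.

\textbf{Step 4. The limit $t\to0$.} Along a sequence $t\to0$, we have $\psi_t\to u$ almost everywhere. The quadratic polynomials $(-\psi_t)^{-\beta}$ then have finite limits almost everywhere in $\Omega$, so their coefficients converge. The limit is nonnegative and has the form $a+b|z-z_0|^2$ with $a,b\ge0$. Its power $-k^*/\beta=-n-n/k$ is integrable on $\Cn$, which forces $a,b>0$.

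Thus $u$ agrees with a bubble almost everywhere, and hence everywhere in $\Omega$ by subharmonicity. A bubble does not tend to zero at any finite point, so $\partial\Omega=\emptyset$.\qed

\appendix
\section{Some properties of $\K(\Omega)$}\label{SA}
The following facts are well known on bounded domains \cite{Ce,Lu}. We include the proofs because we also need them on $\Cn$. They use only the local rule of integration by parts and the comparison principle for bounded $k$-subharmonic functions \cite{DK,Lu}. For bounded $u_0,\dots,u_k\in\K(\Omega)$, define
\[
\En(u_0,\dots,u_k)=c_{n,k}\int_\Omega(-u_0)\,dd^cu_1\wedge\dots\wedge dd^cu_k\wedge(dd^c|z|^2)^{n-k}\in[0,\infty].
\]

\begin{lemma}\label{energy}
(i) The mixed energy is symmetric, and it is nonincreasing in each argument. In particular, $u\le w$ implies $\En(w)\le\En(u)$.

(ii) Let $u,w\in\K$ be continuous and lie above a common bounded element of $\K$ of finite energy. Then
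\[
\En(w)\ge\En(u)+(k+1)\int(u-w)H_k(u).
\]
\end{lemma}
\begin{proof}
(i) Let $\Theta=c_{n,k}\,dd^cu_2\wedge\dots\wedge dd^cu_k\wedge(dd^c|z|^2)^{n-k}$. The function $f_\eps=\max\{u_0,-\eps\}-u_0$ has compact support in $\Omega$. Since $u_1\le0$,
\[
\int_\Omega f_\eps\,dd^cu_1\wedge\Theta=\int_\Omega u_1\,dd^cf_\eps\wedge\Theta\le\int_\Omega(-u_1)\,dd^cu_0\wedge\Theta.
\]
Let $\eps\to0$, and then exchange $u_0$ and $u_1$. This proves symmetry. Monotonicity is obvious in $u_0$, so it holds in every argument.

(ii) By (i), all mixed energies of $u$ and $w$ are finite. Put $\phi=w-u$. Then $g(s)=\En(u+s\phi)$ is a polynomial on $[0,1]$, and $g'(0)=(k+1)\int(u-w)H_k(u)$. With $\Theta_s=c_{n,k}(dd^c(u+s\phi))^{k-1}\wedge(dd^c|z|^2)^{n-k}$, Fubini's theorem gives
\[
\frac{g''(s)}{k(k+1)}=\int(-\phi)\,dd^c\phi\wedge\Theta_s=\int_0^\infty\Big(\int_{\{\phi<-r\}}-\int_{\{\phi>r\}}\Big)dd^c\phi\wedge\Theta_s\ \mathrm dr.
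\]
For $r>0$ both sets are relatively compact. By the comparison principle, the integral over the first is nonnegative and the integral over the second is nonpositive. So $g$ is convex, and $g(1)\ge g(0)+g'(0)$.
\end{proof}

\end{document}
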